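# Shifted convolution sums with theta series beyond the exponent 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a holomorphic or Maass newform of any level and nebentypus, and let $r(n)$ count the representations of $n$ as a sum of two squares. We prove unconditionally that $\sum_{n\le X}\lambda_f(n+h)r(n)\ll X^{2/3-1/2000+\varepsilon}$ uniformly for $1\le h\le X^{12/13}$. For all $1\le h\le X$ we obtain $O(X^{87/128+\varepsilon})$. The same bounds hold for the shifted convolution of two cusp forms.

## 1. Introduction

Let $r_\ell(n)$ be the number of representations of $n$ as a sum of $\ell$ squares, and put $r=r_2$. A *newform* is a cuspidal newform, holomorphic or Maass, of any level and nebentypus. Its normalized Hecke eigenvalues are $\lambda_f(n)$. Throughout, $\theta=7/64$ is the Kim–Sarnak exponent [K].

**Previous results.** The following bounds are known for $\sum_{n\le X}\lambda_f(n+h)r(n)$, up to a factor $X^\varepsilon$.

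| Source | Forms | Shifts | Bound |
|---|---|---|---|
| Luo [L] | holomorphic, weight $\ge4$ | fixed | $X^{11/12}$ |
| Lü–Wu–Zhai [LWZ] | holomorphic, level 1 | $h\le X$ | $X^{5/6}$ |
| Sun [S] | all newforms | $h\le X$ | $X^{11/12+\theta/6}$ |
| Sun [S] | level 1 | $h\le X$ | $X^{7/8+\theta/2}$ |

In Sun's bounds, $\theta$ can be replaced by $0$ for holomorphic $f$.

A stronger benchmark comes from spectral theory. For $\sum_{n\le X}\lambda_f(n+h)\lambda_f(n)$, the work of Good [G] and Jutila [J2] gives $O(X^{2/3+\varepsilon})$. For holomorphic forms of level 1 this is uniform in $h\le X^{2/3}$; see also [NPR]. The same exponent occurs in the additive divisor problem [DI, Mo], where Meurman [Me] obtained the error term $X^\varepsilon(X^{2/3}+X^{1/2}h^{1/8+\theta/2})$ for $h\le X$. To my knowledge, no exponent below $2/3$ was known for any of these sums, even for $h=1$.

**Theorem 1.** *Let $f$ be a newform. Let $b=r$, or $b=\lambda_{f'}$ for a newform $f'$. Then, uniformly for $1\le h\le X$,*
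$$\sum_{n\le X}\lambda_f(n+h)\overline{b(n)}\ll_{f,b,\varepsilon}X^{\varepsilon}\Big(X^{\frac23-\frac1{2000}}+X^{\frac12}h^{\frac{23}{128}}\Big).$$
*In particular, the sum is $O(X^{2/3-1/2000+\varepsilon})$ for $h\le X^{12/13}$, and $O(X^{87/128+\varepsilon})$ for all $h\le X$.*

We also improve the bound $X^{5/4+\varepsilon}$ of [LWZ] for three squares.

**Corollary 2.** *For every newform $f$ and $1\le h\le X$, we have $\sum_{n\le X}\lambda_f(n+h)r_3(n)\ll_{f,\varepsilon} X^{151/128+\varepsilon}$.*

The constant $1/2000$ has not been optimized. The proof needs one factor to be cuspidal, so it does not cover the additive divisor problem. We claim nothing new for $\ell\ge4$.

**Method.** For a smooth sum over an interval of length $Y$ near $X$, the trivial bound is $Y$ and spectral theory gives about $XY^{-1/2}$. The task is therefore to find cancellation when $Y$ is close to $X^{2/3}$.

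After the circle method and Voronoi summation, the sum becomes $\sum_{d,q}K(d,q)F_1\overline{F_2}$. Here $K$ is a Kloosterman fraction, and $F_1,F_2$ are functions on the plane with Fourier support near parabolas. The new step is to cut the plane into small squares and bound the bilinear form on each square by its Schatten 4-norm. A small saving in the four-point correlations of $K$ then suffices. We obtain that saving by using only moduli whose prime factors are small.

Several ingredients are borrowed. The circle method is Jutila's [J1]; factorable moduli were used in it by Munshi [Mu] and Xi [X]. The $q$-analogue of van der Corput's method is due to Heath-Brown [HB] and Graham–Ringrose [GR]. Our use of the Kirillov model follows Blomer–Harcos [BH1]. The counting in §3 is a version of the classical $L^4$ argument of Zygmund, Fefferman and Córdoba.

## 2. Standard tools and reduction to smooth sums

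We take $X$ large, and implied constants may depend on $f$ and $b$. We write $A\lessapprox B$ if $A\ll_\varepsilon X^\varepsilon B$ for every $\varepsilon>0$. *Negligible* means $O_A(X^{-A})$ for every $A$. Put $\delta=1/2000$.

Let $c$ be either of the sequences $\lambda_f$, $b$. The Rankin–Selberg asymptotic formula, or the divisor bound if $c=r$, gives
$$\sum_{x<n\le x+Y}|c(n)|^2\lessapprox Y+X^{3/5}\qquad(0\le x,Y\ll X).\tag{2.1}$$

### The group

Let $N$ be a fixed common multiple of $4$ and the levels. Put $G=SL_2(\mathbb R)$, $\Gamma=\Gamma_1(N)$, and
$$\mathsf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \bar{\mathsf n}(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad \mathsf a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\quad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Haar measure is $dg=y^{-2}dx\,dy\,d\beta$ in both coordinate systems $\mathsf n(x)\mathsf a(y)w\mathsf n(\beta)$ and $\mathsf n(x)\mathsf a(y)\bar{\mathsf n}(\beta)$.

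Let $E_+,E_0,E_-$ be the right derivatives along $\mathsf n(s),\mathsf a(e^s),\bar{\mathsf n}(s)$. The Casimir operator $\mathcal C=E_0^2-E_0+E_+E_-$ acts by $-(\frac14+t^2)$ on a representation with spectral parameter $t$.

Put $\operatorname{ht}(g)=\max_{0\ne v\in\mathbb Z^2}|vg|^{-2}\gg1$. Up to a null set, $\Gamma\backslash G$ is covered by finitely many Siegel sets
$$\{\gamma\,\mathsf n(x)\mathsf a(y)w\mathsf n(\beta):\ 0\le x\le N,\ y\ge(1+\beta^2)/2\},\qquad\gamma\in SL_2(\mathbb Z).$$
On these, $\operatorname{ht}\asymp y/(1+\beta^2)$.

Let $\Psi\ge0$ on $\Gamma\backslash G$, $\gamma\in SL_2(\mathbb Z)$ and $\mathcal S\subset\mathbb R^2$. In either coordinate system, unfolding gives
$$\int_{x=O(1),\ (0,1)g\in\mathcal S}\Psi(\gamma g)\,dg\ll\int_{\Gamma\backslash G}\Psi(g)\,\#\{v\in\mathbb Z^2\text{ primitive}:vg\in\mathcal S\}\,dg.\tag{2.2}$$
If $\mathcal S$ is a disc of radius $\varrho$, a reduced basis of $\mathbb Z^2g$ shows that the count is $O((1+\varrho^2)\operatorname{ht}(g))$. If the disc is centred at $0$, the count is $O(1+\varrho^2)$.

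### Automorphic functions

For $V\in C_c^\infty(0,\infty)$ there is a smooth function $\phi^c_V$ on $\Gamma\backslash G$, linear in $V$, with
$$\phi^c_V(\mathsf n(x)\mathsf a(y))=y^{1/2}\sum_{n\ge1}c(n)V(ny)e(nx).\tag{2.3}$$
For a newform, it is the vector with Kirillov function $u^{1/2}V(u)$ [BH1, BH2]. For $c=r$, it is the theta function attached by the Weil representation to $v\mapsto V(|v|^2)$ on $\mathbb R^2$.

The operators $E_+,E_0,E_-$ act on $V$ by
$$2\pi iu,\qquad u\partial_u+\tfrac12,\qquad-(2\pi iu)^{-1}\big((u\partial_u)^2+t_c^2\big),\tag{2.4}$$
where $t_c$ is the fixed spectral parameter.

We use Voronoi summation in the form of the Fourier expansion at an arbitrary cusp. For $\gamma\in SL_2(\mathbb Z)$,
$$\phi^c_V(\gamma\,\mathsf n(x)\mathsf a(y)w\mathsf n(\beta))=y^{1/2}\sum_{m\in\mathbb Z}c_\gamma(m)\,e\Big(\frac{mx}N\Big)\int V(u)e(\beta u)\,\mathcal J\Big(\frac{myu}N\Big)du.\tag{2.5}$$
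See [CPS, AC]; for $c=r$ this is Poisson summation. The term $m=0$ occurs only for $c=r$, and then $\mathcal J(0)=1$.

The Bessel kernel $\mathcal J(-z^2)$ decays exponentially with all its derivatives. For $z\gg1$,
$$\mathcal J(z^2)=z^{-1/2}\sum_\pm\omega_\pm(z)e(\pm2z),\qquad z^j\omega_\pm^{(j)}(z)\ll_j1.\tag{2.6}$$
The coefficients satisfy
$$\sum_{|m|\le M}|c_\gamma(m)|^4\ll M^{1+\varepsilon}\qquad(M\ge1).\tag{2.7}$$
For $c=r$ this follows from the divisor bound. In the cuspidal case, $c_\gamma(\pm m)$ is a finite linear combination of dilated newform coefficients. Then (2.7) follows from Rankin–Selberg theory for the Gelbart–Jacquet lift [GJ].

### Two propositions

For $1\ll T\ll X$, write $V\in\mathcal V(T)$ if $V$ is supported in $[T,T+O(1)]$ and $V^{(j)}\ll_j1$ for all $j\ge0$. By (2.4), the operators $E_+$, $T^{-1}E_0$ and $T^{-1}E_-$ preserve $\mathcal V(T)$.

Put $\phi_V=\phi_V^{\lambda_f}$ and $\psi_V=\phi_V^b$. For $V_j\in\mathcal V(T_j)$, let $\Phi=\phi_{V_1}\overline{\psi_{V_2}}$ and
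$$S=\sum_n\lambda_f(n+h)\overline{b(n)}\,V_1\Big(\frac{n+h}Y\Big)\overline{V_2\Big(\frac nY\Big)}=Y\int_0^1\Phi(\mathsf n(x)\mathsf a(1/Y))e(-hx)\,dx.\tag{2.8}$$

**Proposition A.** *If $1\le h,Y\le X$ and $T_2\ll T_1\ll X/Y$, then*
$$S\lessapprox X^{1/2}\big((T_1T_2)^{1/4}+h^{1/8+\theta/2}+X^\theta\big).$$

**Proposition B.** *If $1\le h\le X$, $X^{2/3-\delta}\le Y\le X^{2/3+2\delta}$ and $T_1\asymp T_2\asymp X/Y$, then $S\lessapprox X^{2/3-\delta}$.*

*Proof of Theorem 1 and Corollary 2.* Let $x\le X$, and take a smooth Whitney partition of unity on $(0,x)$. For each dyadic $Y\le x$ it has $O(1)$ pieces $V_2(n/Y)$. Each is supported on an interval of length $O(Y)$ at distance $\asymp Y$ from $\{0,x\}$.

By Cauchy's inequality and (2.1), the endpoint and the pieces with $Y<X^{2/3-\delta}$ contribute $\lessapprox X^{2/3-\delta}$. Each of the other $O(\log X)$ pieces is a sum (2.8). Indeed, choose $V_1=1$ on $h/Y+\operatorname{supp}V_2$, with $T_1\asymp T_2+h/Y$.

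Take $x=X$, and note that $1/8+\theta/2=23/128$. Each piece has either $T_2\asymp1$ or $T_1\asymp T_2\asymp X/Y$. Proposition A gives the required bound in the first case. It also does so in the second case if $Y\ge X^{2/3+2\delta}$. Proposition B covers the remaining pieces. This proves Theorem 1.

For arbitrary $x\le X$, Proposition A alone bounds the sum over $n\le x$ by $\lessapprox X^{2/3+\delta/2}+X^{87/128}\ll X^{87/128}$. Write $r_3(n)=\sum_{k^2\le n}r(n-k^2)$. Apply the last bound, with $2X$ in place of $X$, to the $O(X^{1/2})$ shifts $h+k^2$. The terms $n=k^2$ are harmless by (2.1). This proves Corollary 2. ∎

## 3. Fourth moments

**Lemma 3.** *Let $V\in\mathcal V(T)$, $V'\in\mathcal V(T')$ and $Y\ge1$. Then*

(a) $\displaystyle\int_{\Gamma\backslash G}|\phi_V|^4\operatorname{ht}\,dg\lessapprox1$;

(b) $\|\phi_V\overline{\psi_{V'}}\|_{L^2(\Gamma\backslash G)}\lessapprox1$;

(c) $\displaystyle\int_0^1|\phi_V(\mathsf n(x)\mathsf a(1/Y))|^4dx\lessapprox1+T^2/Y$.

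*Proof.* Fix a Siegel set. For either sequence $c$, let $\phi^*$ be the part $m\ne0$ of (2.5). We claim that, on this set,
$$\phi^*\ll_AX^2(1+\operatorname{ht}/X)^{-A},\qquad\int|\phi^*|^4\operatorname{ht}\,dg\lessapprox1.\tag{3.1}$$

Put $s=\sqrt{y/N}$. Up to conjugation and the change $\beta\mapsto-\beta$, the function $\phi^*$ is a sum of at most three series
$$\sum_{m\ge1}c'(m)e\Big(\pm\frac{mx}N\Big)\Big(\frac{s^2}{mT}\Big)^{1/4}I_m,\qquad I_m=\int V_0(u)\,\omega(s\sqrt{mu})\,e(\beta u-2s\sqrt{mu})\,du.$$
Here $V_0\in\mathcal V(T)$, the function $\omega$ is as in (2.6), and $c'$ satisfies (2.7).

By the second derivative test, the $m$-th term is $O(|c'(m)|(T/m)^{1/2})$. For a large constant $C$, integration by parts gives
$$I_m\ll_A(s^2m/T)^{-A}\quad\text{if }s^2m/T\ge C(1+\beta^2).\tag{3.2}$$
These two estimates prove the first part of (3.1).

We have $\operatorname{ht}\,dg\asymp dx\,\frac{ds}s\,\frac{d\beta}{1+\beta^2}$. By the bound just proved, we may discard the regions $\operatorname{ht}>X^2$ and $|\beta|>X^9$.

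Split dyadically into $s\asymp s_0$ and $m\asymp M$, and put $U=\sqrt T/s_0$. By (3.2) we may assume $M/U^2\lessapprox1+\beta^2$. Since $1+\beta^2\ll s_0^2$, this gives
$$M\lessapprox T,\qquad(1+\beta^2)^{-1}\lessapprox U^2/(U^2+M).$$
Also $s^2/(mT)\asymp1/(U^2M)$. By positivity, it suffices to bound
$$\frac1{M(U^2+M)}\int_0^N\!\!\int\!\!\int_{\mathbb R}\Big|\sum_{m\asymp M}c''(m)e\Big(\pm\frac{mx}N\Big)I_m\Big|^4d\beta\ \eta\Big(\frac s{s_0}\Big)\frac{ds}{s_0}\,dx,\tag{3.3}$$
where $c''(m)\ll|c'(m)|$ and $0\le\eta\in C_c^\infty(0,\infty)$.

Substitute $\beta=vs/\sqrt T$. The phase in $I_m$ becomes $s\vartheta_m(u)$, where
$$\vartheta_m(u)=vu/\sqrt T-2\sqrt{mu},\qquad\sqrt T\,\vartheta_m'(u)=v-\sqrt m+O(\sqrt M/T).$$
For $j\ge2$ we have $\sqrt T\,\vartheta_m^{(j)}\ll_j\sqrt M/T$. Put $\Lambda=X^\varepsilon(U+\sqrt M/T)$. If $|v-\sqrt m|>\Lambda$, then $I_m\ll_A(|v-\sqrt m|/U)^{-A}$, so these terms may be removed. For the remaining terms,
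$$\vartheta_m(u)=v\sqrt T-2\sqrt{mT}+O(\Lambda/\sqrt T).$$

Now expand the fourth power. The $x$-integral forces $m_1+m_2=m_3+m_4$. Since $s_0\Lambda/\sqrt T\ge X^\varepsilon$, the $s$-integral is negligible unless
$$\sqrt{m_1}+\sqrt{m_2}-\sqrt{m_3}-\sqrt{m_4}\ll\Lambda/T.$$
The surviving quadruples satisfy $|m_i-m_j|\ll\sqrt M\Lambda$ and
$$|(m_1-m_3)(m_1-m_4)|=|m_1m_2-m_3m_4|\ll M^{3/2}\Lambda/T\lessapprox\sqrt M\Lambda.$$
So the number of them with one prescribed entry is $\lessapprox1+\sqrt M\Lambda\lessapprox1+U\sqrt M$.

Since $I_m\ll1$, Plancherel's theorem gives $\int|I_m|^4d\beta\ll1$. By the arithmetic–geometric mean inequality and (2.7), the expression (3.3) is therefore
$$\lessapprox\frac{1+U\sqrt M}{U^2+M}\ll1.$$
This proves (3.1), and hence (a).

For (b), the term $m=0$ of $\psi_{V'}$ is $O(y^{1/2}(1+|\beta|)^{-1})=O(\operatorname{ht}^{1/2})$. Now use Cauchy's inequality, (3.1), and $\int_{\operatorname{ht}\le X^2}\operatorname{ht}\,dg\ll\log X$.

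For (c), apply Sobolev's inequality on the square $|s|,|z|\le1/T$ to $\phi_V(\mathsf n(x)\mathsf a(e^s/Y)\bar{\mathsf n}(z))$. Here $\partial_z$ acts as $E_-$, and $\partial_s$ acts as $E_0-zE_-$. Thus the integral in (c) is bounded by $O(1)$ expressions
$$\frac{T^2}Y\int_{0\le x\le1,\ (0,1)g\in\mathcal S}|\phi_{\tilde V}(g)|^4dg,$$
where $\tilde V\in\mathcal V(T)$ and $\mathcal S$ is a disc of radius $O(\sqrt Y/T)$. Now (2.2) and (a) give (c). ∎

## 4. Proof of Proposition A

We recall the spectral theory needed; see [CPS, BH1, BH2]. We have $L^2(\Gamma\backslash G)=\mathbb C\oplus\int\pi\,d\pi$, the integral covering the cuspidal and Eisenstein spectrum. The parameter $t_\pi$ is real, or imaginary with $|t_\pi|\le\theta$, or equal to $i(k-1)/2$ for a discrete series of weight $k\ge2$. If a smooth function has all its derivatives in $L^2$, its spectral expansion converges locally uniformly.

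For smooth $\varphi\in\pi$, put $W_\varphi(y)=\int_0^1\varphi(\mathsf n(x)\mathsf a(y))e(-hx)\,dx$. Unitarity of the Kirillov model gives
$$\int_0^\infty|W_\varphi(y)|^2\frac{dy}y\le\frac{\nu_\pi(h)}h\|\varphi\|^2,\tag{4.1}$$
where $\nu_\pi(h)$ is the usual weight in the Kuznetsov and Petersson formulas. In terms of a normalized generator of $\pi$:

- For a Maass form or Eisenstein series of weight $k\in\{0,1\}$ with $h$-th term $\alpha_hW_{k/2,it}(4\pi hy)e(hx)$, we have $\nu_\pi(h)\asymp h|\alpha_h|^2(1+|t|)^k/\cosh\pi t$.
- For a holomorphic form $\sum\alpha_ne(nz)$ of weight $k$, we have $\nu_\pi(h)\asymp\Gamma(k)(4\pi h)^{1-k}|\alpha_h|^2$. For an antiholomorphic form, $\nu_\pi(h)=0$.

For $K\ge1$ we have the standard estimate
$$\int_{|t_\pi|\le K}\nu_\pi(h)\,d\pi\ll(hK)^\varepsilon\min(K^2+h^{1/2},\,K^2h^{2\theta}).\tag{4.2}$$
The first bound comes from the Kuznetsov formula and Weil's bound; see [T1, Lemma 2.9], and [DFI, T2] for nebentypus. The second comes from newform theory and the Kim–Sarnak bound. The minimum is at most $K^2+Kh^{1/4+\theta}$.

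Fix $\varphi\in\pi$. Put $t=t_\pi$, $\lambda=1+|t|$ and $\mathcal D=y\,d/dy$. Define
$$W(y)=W_\varphi\Big(\frac y{hT_1}\Big),\qquad U(y)=-\frac{2\pi i}{T_1}W_{E_-\varphi}\Big(\frac y{hT_1}\Big).$$
The Casimir equation reads
$$(\mathcal D-\tfrac12)^2W+t^2W=yU.\tag{4.3}$$
By (4.1), the functions $W$, $\mathcal DW$ and $U$ lie in $L^2(dy/y)$. Norms in the next lemma refer to this space.

**Lemma 4.** $|W(y)|^2\ll\big(y/\lambda+\mathbf 1_{|t|\le1}\,y^{1-2\theta}\big)(\|W\|^2+\|U\|^2)$.

*Proof.* Normalize so that $\|W\|^2+\|U\|^2=1$. Let $\eta$ be a smooth cutoff at scale $y_1$, equal to $1$ on $(0,y_1]$ and to $0$ beyond $2y_1$. Multiply (4.3) by $\eta^2\overline W$ and integrate by parts. This gives $\|\eta\mathcal DW\|^2\ll\|\eta\mathcal DW\|+\lambda^2+y_1$, so
$$\int_0^{y_1}|\mathcal DW|^2\frac{dy}y\ll\lambda^2+y_1.\tag{4.4}$$
Hence $|W(y)|^2\le2\int_0^y|W\,\mathcal DW|\frac{du}u\ll\lambda+y^{1/2}$. This suffices when $y\ge\lambda^2$.

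Now let $y\le\lambda^2$. The function $W_0=y^{-1/2}W$ satisfies $\mathcal D^2W_0+t^2W_0=y^{1/2}U$. There are three cases.

*Case 1: $t$ is real and $|t|>1$.* Put $\mathcal E=|\mathcal DW_0|^2+t^2|W_0|^2$. Then $\mathcal D\mathcal E=2\operatorname{Re}\big(U\,\overline{(\mathcal D-\frac12)W}\big)$. By (4.4), $\mathcal E$ has variation $O(\lambda)$ on $(0,2\lambda^2]$ and mean value $O(1)$ on $[\lambda^2,2\lambda^2]$. So $\mathcal E(y)\ll\lambda$, and $|W_0(y)|^2\ll1/\lambda$.

*Case 2: discrete series of weight $k\ge2$.* Here $W_0$ and $\mathcal DW_0$ are $O_\varphi(y^{(k-1)/2})$ at $0$ and decay rapidly at infinity. Integration by parts gives
$$\|\mathcal DW_0\|^2+|t|^2\|W_0\|^2=-\int U\overline W\,\frac{dy}y\le1.$$
Thus $|W_0(y)|^2\le2\|W_0\|\|\mathcal DW_0\|\ll1/\lambda$.

*Case 3: $|t|\le1$ and $|\operatorname{Im}t|\le\theta$.* By (4.4), $W_0$ and $\mathcal DW_0$ are both $O(1)$ at some $y_1\in[4,8]$. Solve the equation from $y_1$ by variation of constants. For $0\le\ell\le\log(y_1/y)$, the kernels $\cos(t\ell)$ and $t^{-1}\sin(t\ell)$ are $O(y^{-\theta})$. Also $\int_0^8u^{1/2}|U(u)|\frac{du}u\ll1$. Hence $W_0(y)\ll y^{-\theta}$. ∎

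Apply Lemma 4 at $y=hT_1/Y$ to each spectral component $\Phi_\pi$ of $\Phi$. Using (4.1) and $YT_1\ll X$, we get
$$Y^2|W_{\Phi_\pi}(1/Y)|^2\ll X\nu_\pi(h)\Big(\frac1{1+|t_\pi|}+\mathbf 1_{|t_\pi|\le1}\Big(\frac Xh\Big)^{2\theta}\Big)\sum_{j=0}^1\|(E_-/T_1)^j\Phi_\pi\|^2.$$

Put $K_0=(T_1T_2)^{1/2}$. Apply Cauchy's inequality, with the weights $(1+|t_\pi|/K_0)^{\pm4}$, to $S=Y\int W_{\Phi_\pi}(1/Y)\,d\pi$. Summing (4.2) dyadically gives
$$|S|^2\lessapprox X\big(K_0+h^{1/4+\theta}+X^{2\theta}\big)\sum_{i,j\in\{0,1\}}\big\|(\mathcal C/K_0^2)^i(E_-/T_1)^j\Phi\big\|^2.$$

Finally, the Leibniz rule gives
$$\mathcal C(\phi\bar\psi)=(\mathcal C\phi)\bar\psi+\phi\,\overline{\mathcal C\psi}+2E_0\phi\,\overline{E_0\psi}+E_+\phi\,\overline{E_-\psi}+E_-\phi\,\overline{E_+\psi}.$$
So each function in the sum over $i,j$ is a sum of $O(1)$ products $\phi_V\overline{\psi_{V'}}$ with $V\in\mathcal V(T_1)$ and $V'\in\mathcal V(T_2)$. Lemma 3(b) completes the proof. ∎

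## 5. A local bilinear inequality

Write points of the plane as $z=(\xi,\tau)$, and put $\langle z\rangle=1+|z|$. For $H,E\ge1$ and $\kappa_1,\kappa_2\asymp1$, let
$$\Omega_j=\{\eta\in\mathbb R^2:\ |\eta_2|\le E,\ |\eta_1-\kappa_j\eta_2^2|\le1/H\}.$$

**Lemma 5.** *There are smooth functions $k_1,k_2$, depending only on these parameters and satisfying*
$$|k_j(z)|+|\partial_\xi k_j(z)|\ll E^{O(1)}H^{-1}\langle z\rangle^{-1/2},\tag{5.1}$$
*with the following property. Let $F_j\in L^2(\mathbb R^2)$ have Fourier support in $\Omega_j$. Then for any finite family of points $z_v$ and complex numbers $K_v$,*
$$\Big|\sum_vK_vF_1(z_v)\overline{F_2(z_v)}\Big|\ll\|F_1\|_4\|F_2\|_2\,\mathcal T^{1/4}.$$
*Here*
$$\mathcal T=\sum_{v_1,\dots,v_4}K_{v_1}\overline{K_{v_2}}K_{v_3}\overline{K_{v_4}}\,\Theta(z_{v_1},\dots,z_{v_4})\ge0,$$
$$\Theta(z_1,\dots,z_4)=\mu\cdot k_1(z_1-z_2)k_2(z_2-z_3)k_1(z_3-z_4)k_2(z_4-z_1),$$
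*and $\mu=(H-\max_{i,j}|\xi_i-\xi_j|)_+\,(H-\max_{i,j}|\tau_i-\tau_j|)_+$.*

*Proof.* Fix a Schwartz function $\chi$ with Fourier support in the unit disc and $\int_{[0,1]^2}|\chi|^2=1$. For $y\in\mathbb R^2$, put $B_y=y+[0,H]^2$ and $F_{j,y}(z)=F_j(z)\chi((z-y)/H)$. The sum to be bounded equals
$$H^{-2}\int_{\mathbb R^2}\sum_{z_v\in B_y}K_vF_{1,y}(z_v)\overline{F_{2,y}(z_v)}\,dy.\tag{5.2}$$

Fix $0\le\omega\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. For a large constant $C$, the function
$$\omega_j(\eta)=\omega\Big(\frac{H(\eta_1-\kappa_j\eta_2^2)}{CE}\Big)\,\omega\Big(\frac{\eta_2}{2E}\Big)$$
equals $1$ on the Fourier support of $F_{j,y}$. Define
$$k_j(z)=\int\omega_j(\eta)e(\eta\cdot z)\,d\eta=\frac{CE}H\,\hat\omega\Big(-\frac{CE\xi}H\Big)\int\omega\Big(\frac u{2E}\Big)e(\kappa_j\xi u^2+\tau u)\,du.$$
Then (5.1) follows from the second derivative test when $|\tau|\ll E|\xi|$, and from the first derivative test otherwise.

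By Fourier inversion, the inner sum in (5.2) is the pairing of $\hat F_{1,y}$ and $\hat F_{2,y}$ against the kernel
$$\mathcal M_y(\eta,\zeta)=\sqrt{\omega_1(\eta)\omega_2(\zeta)}\sum_{z_v\in B_y}K_v\,e((\eta-\zeta)\cdot z_v).$$
Its absolute value is therefore at most $\|F_{1,y}\|_2\|F_{2,y}\|_2\,\mathcal T_y^{1/4}$, where
$$\mathcal T_y=\operatorname{tr}(\mathcal M_y\mathcal M_y^*)^2=\int\mathcal M_y(\eta,\zeta)\overline{\mathcal M_y(\eta,\zeta')}\mathcal M_y(\eta',\zeta')\overline{\mathcal M_y(\eta',\zeta)}\,d\eta\,d\eta'\,d\zeta\,d\zeta'.$$
Expand the four sums. Since $\mu$ is the area of $\{y:z_1,\dots,z_4\in B_y\}$, we find $\int\mathcal T_y\,dy=\mathcal T$.

Finally, $\int\|F_{2,y}\|_2^2\,dy\ll H^2\|F_2\|_2^2$, and Cauchy's inequality gives $\int\|F_{1,y}\|_2^4\,dy\ll H^4\|F_1\|_4^4$. Apply Hölder's inequality to (5.2). ∎

## 6. Proof of Proposition B

### 6.1. Parameters

Put $\Delta=X^\delta$ and write $Y=X^{2/3}Z/\Delta$, so that $1\le Z\le\Delta^3$. We must show $S/Y\lessapprox1/Z$. Set
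$$T=\frac XY,\qquad\rho=\frac Y{T^2}=\Big(\frac Z\Delta\Big)^3,\qquad R=\Delta^6,\qquad Q=RY^{1/2},\qquad M=R^2T,$$
$$H=\Delta^9Z^{-2},\qquad\sigma=\Delta^{-18},\qquad D=\Big\lfloor\frac Q{R^2H}\Big\rfloor,\qquad P=Q^{1/100}.$$
Direct substitution gives $Q^2=\rho MT$, $X^{1/3}\le Q\le X^{0.34}$, $1\le H\le T^{1/2}$, and
$$\rho H\ge1,\qquad R\le\rho^{1/2}H,\qquad\rho^2H\ge Z^4,\qquad H^2\sigma=Z^{-4}.\tag{6.1}$$
We also have
$$D\sigma^8\ge X^{1/4},\qquad P^3Q^4=o(D^5\sigma^{30}).\tag{6.2}$$
Indeed, $D\sigma^8\gg X^{1/3}\Delta^{-160}$ and $P^3\le X^{0.0102}$, while
$$D^5\sigma^{30}Q^{-4}\asymp Y^{1/2}R^{-9}H^{-5}\sigma^{30}\ge X^{1/3}\Delta^{-640}=X^{1/75}.$$

Let $\mathcal Q$ be the set of products of $100$ distinct primes $p\in[P,2P]$ with $p\equiv1\pmod N$ and $p\nmid h$. Then $\mathcal Q\subset[Q,2^{100}Q]$. Only $O(1)$ primes in $[P,2P]$ divide $h$, so
$$L:=\sum_{q\in\mathcal Q}\varphi(q)\gg Q^2(\log X)^{-100}.$$

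### 6.2. The circle method

Following Jutila, define on $\mathbb R/\mathbb Z$
$$J(x)=\frac YL\sum_{q\in\mathcal Q}\ \sum_{\substack{a\bmod q\\(a,q)=1}}\mathbf 1_{[0,1/Y]}\Big(x-\frac aq\Big).$$
Its mean is $1$. Ramanujan sums are bounded by $(q,k)$, so for $k\ne0$ we have
$$\hat J(k)\ll QL^{-1}|k|^\varepsilon\min(1,Y/|k|).$$
Thus $\|1-J\|_2^2\lessapprox R^{-2}$. The fractions $a/q$ are spaced $\gg Q^{-2}$ apart, so $J\lessapprox1$. Hence $\|1-J\|_4\lessapprox R^{-1/2}$.

By (2.1) and (2.3), $\int_0^1|\psi_{V_2}(\mathsf n(x)\mathsf a(1/Y))|^2dx\lessapprox1$. By Hölder's inequality and Lemma 3(c), inserting $J$ into the integral in (2.8) changes it by
$$\lessapprox(1+1/\rho)^{1/4}R^{-1/2}\ll1/Z.$$
It remains to bound
$$S'=\frac1L\int_0^1\Big|\sum_{q\in\mathcal Q}\sum_{\substack{a\bmod q\\(a,q)=1}}e\Big(-\frac{ha}q\Big)\,\Phi\Big(\mathsf n\Big(\frac aq+\frac\beta Y\Big)\mathsf a\Big(\frac1Y\Big)\Big)\Big|\,d\beta.$$

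### 6.3. Passing to the plane

Index the fractions by pairs $v=(d,q)$ with $0\le d<q$ and $aNd\equiv-1\pmod q$. Choose the representative $a$ divisible by $N$. Then $\gamma=\begin{pmatrix}a&*\\q&-Nd\end{pmatrix}\in SL_2(\mathbb Z)$ is congruent to $w$ modulo $N$, and
$$\mathsf n(a/q+\beta/Y)\,\mathsf a(1/Y)=-\gamma\,\mathsf n(Nd/q)\,\mathsf a(Y/q^2)\,w\,\mathsf n(\beta).$$

Put
$$z_v=\Big(\frac{Md}q,\frac{TQ}q\Big),\qquad K_v=K(d,q)=\mathbf 1_{(d,q)=1}\,e\Big(\frac{h\overline{Nd}}q\Big),$$
where $\overline{Nd}$ is the inverse modulo $q$. Fix $\chi_0\in C_c^\infty(\mathbb R\times(0,\infty))$ equal to $1$ on $[0,1]\times[2^{-100},1]$. For $0\le\beta\le1$ define
$$F_1(\xi,\tau)=\chi_0\Big(\frac\xi M,\frac\tau T\Big)\,\phi_{V_1}\Big(w^{-1}\mathsf n\Big(\frac{N\xi}M\Big)\mathsf a\Big(\frac{\tau^2}{R^2T^2}\Big)w\,\mathsf n(\beta)\Big).$$
Define $F_2$ in the same way from $\psi_{V_2}$. The sum inside $S'$ is exactly $\sum_vK_vF_1(z_v)\overline{F_2(z_v)}$.

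*Fourier support.* Insert (2.5), with $y=\tau^2/(RT)^2\asymp R^{-2}$. The terms $m<0$ are negligible, since $T/R^2\ge X^{1/4}$. The terms $m>X^\varepsilon M$ are negligible by integration by parts in $u$.

By (2.6), each other term is an integral over $u=T_j+O(1)$ of plane waves with frequencies
$$(\eta_1,\eta_2)=\Big(\frac mM,\ \pm\frac{2\sqrt{mu/N}}{RT}\Big).$$
The amplitudes are smooth at scale $M$ in $\xi$ and at scale $T$ in $\tau$. This description includes the term $m=0$.

With $\kappa_j=NT/(4T_j)$, these frequencies satisfy $\eta_2\ll X^{\varepsilon/2}$ and $\eta_1-\kappa_j\eta_2^2\ll X^\varepsilon/T$. Take $E=X^\varepsilon$. Since $H\le T^{1/2}$, the function $F_j$ has Fourier support in $\Omega_j$, up to an error negligible in both $L^2$ and $L^\infty$.

*Norms.* Parseval's identity in $\xi$, together with (2.6) and (2.7), gives
$$\|F_2\|_2^2\lessapprox\frac{MT}{R^2}\Big(1+\sum_{1\le m\le X^\varepsilon M}|b_{w^{-1}}(m)|^2\frac R{\sqrt{mT}}\Big)\lessapprox MT.$$
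For $F_1$, note that $d\xi\,d\tau\,d\beta\asymp MTR^{-2}dg$. The bottom rows $y^{-1/2}(1,\beta)$ lie in a disc of radius $O(R)$ centred at $0$. So (2.2) and Lemma 3(a) give
$$\int_0^1\|F_1\|_4^4\,d\beta\lessapprox MT.$$

The quantity $\mathcal T$ in Lemma 5 does not depend on $\beta$. That lemma yields
$$S'\lessapprox Q^{-2}(MT)^{3/4}\mathcal T^{1/4}+X^{-1}=\Big(\frac{\mathcal T}{\rho^3Q^2}\Big)^{1/4}+X^{-1}.$$
It now suffices to prove
$$\mathcal T\lessapprox\rho^3Q^2Z^{-4}.\tag{6.3}$$

### 6.4. Four-point correlations

**Lemma 6.** *Let $q_1,\dots,q_4\in\mathcal Q$ and $s_1,\dots,s_4\in\mathbb Z$, with all $|q_i-q_j|$ and $|s_i-s_j|$ at most $\Delta^{14}$. Suppose that the multisets $\{(s_1,q_1),(s_3,q_3)\}$ and $\{(s_2,q_2),(s_4,q_4)\}$ differ. Then for any interval $\mathcal I$ of at most $D$ integers,*
$$\mathfrak S:=\sum_{d\in\mathcal I}K(d+s_1,q_1)\overline{K(d+s_2,q_2)}K(d+s_3,q_3)\overline{K(d+s_4,q_4)}\lessapprox\sigma D.$$

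*Proof.* Let $m=\operatorname{lcm}(q_1,\dots,q_4)\ll Q^4$, which is squarefree. By the Chinese remainder theorem, the summand is a product of $p$-periodic factors over $p\mid m$. The factor at $p$ vanishes at no more than four residues. Elsewhere it equals $e(f_p(d)/p)$, where
$$f_p(d)=\sum_{i:\,p\mid q_i}(-1)^{i-1}\frac{h\,(Nq_i/p)^{-1}}{d+s_i}\in\mathbb F_p(d).$$
Call $p$ *good* if $f_p\ne0$, and *bad* otherwise.

*Step 1: there are many good primes.* Call a modulus $q$ *active* if some pair $(s,q)$ has different multiplicities in the two multisets. At least one of the $q_i$ is active. An inactive value occurs at least twice among the $q_i$, so there is at most one inactive value.

Let $\Pi$ be the product of the nonzero numbers among $|q_i-q_j|$ and $|s_i-s_j|$ for $i<j$. Then $\Pi\le\Delta^{168}\le Q^{1/3}$. Suppose that $p\nmid\Pi$ divides an active modulus. Then $p$ divides no different modulus $q_i$, and distinct $s_i$ remain distinct modulo $p$. Since $p\nmid2h$, the function $f_p$ has a pole, so $p$ is good.

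Hence the good primes have product at least $Q^{2/3}$, and the bad primes have product $O(Q^{4/3})$.

*Step 2: factor the modulus.* Form $m_0$ by multiplying good primes together for as long as the product stays at most $D^2\sigma^{16}$. Either all good primes are used, or $m_0\ge D^2\sigma^{16}/(2P)$. In both cases, by (6.2),
$$\sigma^{-16}\le m_0\le D^2\sigma^{16},\qquad\frac m{m_0}\ll\frac{PQ^4}{D^2\sigma^{16}}=o\Big(\frac{D^3\sigma^{14}}{P^2}\Big).$$
The same greedy procedure therefore gives a factorization $m/m_0=m_1m_2m_3$ with
$$m_1\le D\sigma^2,\qquad m_2\le D\sigma^4,\qquad m_3\le D\sigma^8.$$

*Step 3: differencing.* Put $L_j=\lfloor D/m_j\rfloor$. Let $|u|,|u'|\le1$, with $u$ supported on an interval of at most $D$ integers and $u'$ periodic modulo $m_j$. Averaging over the shifts $d\mapsto d+lm_j$ and applying Cauchy's inequality gives
$$\Big|\frac1D\sum_du(d)u'(d)\Big|^2\ll\frac1{L_j}+\frac1{L_j}\sum_{l=1}^{L_j}\Big|\frac1D\sum_du(d+lm_j)\overline{u(d)}\Big|.$$
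Using this for $j=1,2,3$, we get
$$\Big|\frac{\mathfrak S}D\Big|^8\ll L_1^{-4}+L_2^{-2}+L_3^{-1}+\frac1{L_1L_2L_3}\sum_{1\le l_j\le L_j}\frac{|\mathfrak S(l_1,l_2,l_3)|}D.$$
Here $\mathfrak S(l_1,l_2,l_3)$ is an incomplete exponential sum modulo $m_0$. Its phase at $p$ is the third difference of $f_p$ with steps $l_1m_1,l_2m_2,l_3m_3$, and at most $32$ residues modulo $p$ are excluded.

A nonempty proper subset of $\mathbb F_p$ is not invariant under any nonzero translation. Apply this to the set of poles at each differencing step. It shows that for $p\nmid l_1l_2l_3$ the phase has between $1$ and $32$ poles, all simple. Completion and Weil's bound therefore give
$$\mathfrak S(l_1,l_2,l_3)\lessapprox(1+D/m_0)\,m_0^{1/2}\,(m_0,l_1l_2l_3)^{1/2}.$$
The greatest common divisor is $\lessapprox1$ on average. Thus
$$|\mathfrak S/D|^8\lessapprox\sigma^8+m_0^{1/2}/D+m_0^{-1/2}\ll\sigma^8.\qquad∎$$

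### 6.5. Proof of (6.3)

Let $\mathcal P$ be the set of all integer pairs $v=(d,q)$ with $Q\le q\le2^{100}Q$ and $|d|\le3q$. It has $O(Q^2)$ elements. The points $z_v$ lie on horizontal lines spaced $\gg T/Q=\rho^{-1/2}R^{-1}$ apart. On each line they are spaced $\gg M/Q=\rho^{-1/2}R$ apart.

By (6.1), a disc of radius $\varrho$, with $1\le\varrho\ll H$, therefore contains
$$\ll(1+\varrho\rho^{1/2}R)(1+\varrho\rho^{1/2}/R)\ll\varrho\,\rho H$$
of these points. Hence, for every $z$,
$$\sum_{\substack{v\in\mathcal P\\|z_v-z|\le4H}}1\ll\rho H^2,\qquad\sum_{\substack{v\in\mathcal P\\|z_v-z|\le4H}}\langle z_v-z\rangle^{-1}\lessapprox\rho H.\tag{6.4}$$

Write $z_i=z_{v_i}$ and $z_5=z_1$. By (5.1), we have $\Theta\lessapprox\Theta^*$, where
$$\Theta^*=H^{-2}\,\mathbf 1_{\max|z_i-z_j|\le4H}\prod_{i=1}^4\langle z_i-z_{i+1}\rangle^{-1/2}.$$
The product is at most $\langle z_1-z_2\rangle^{-1}\langle z_3-z_4\rangle^{-1}+\langle z_2-z_3\rangle^{-1}\langle z_4-z_1\rangle^{-1}$. So (6.4) gives
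$$\sum_{\mathcal P^4}\Theta^*\lessapprox H^{-2}\cdot Q^2\cdot(\rho H)^2\cdot\rho H^2=\rho^3Q^2H^2.\tag{6.5}$$

*Diagonal terms.* These are the terms with $\{v_1,v_3\}=\{v_2,v_4\}$ as multisets. By (6.4) and (6.1), their contribution to $\mathcal T$ is
$$\lessapprox H^{-2}Q^2\rho H\le\rho^3Q^2Z^{-4}.$$

*Off-diagonal terms.* Write $v_i=(d+s_i,q_i)$ with $s_1=0$, and fix the $s_i$ and $q_i$. If some corresponding term is nonzero, then $\mu\ne0$ for that term. This forces
$$|q_i-q_j|,\ |s_i-s_j|\ll HQ/T\le\Delta^{27/2},$$
so Lemma 6 applies.

As $d$ varies, the coordinates $\tau_i$ stay fixed, and
$$|\partial_d(\xi_i-\xi_j)|=\frac{M|\tau_i-\tau_j|}{TQ}\le\frac{R^2H}Q\le\frac1D.$$
Split the integers $d$ into blocks of length $D$, and consider a block containing a nonzero term. All its quadruples lie in $\mathcal P^4$, and each difference $z_i-z_j$ moves by at most $1$ across it.

By (5.1) and the formula for $\mu$, the supremum and the total variation of $\Theta$ on the block are both $\lessapprox D^{-1}\sum_{d\in\text{block}}\Theta^*$. The conditions $0\le d+s_i<q_i$ cut out a subinterval of the block. So partial summation and Lemma 6 bound the contribution of the block by
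$$\lessapprox\sigma\sum_{d\in\text{block}}\Theta^*.$$

Now sum over the blocks and over all $s_i,q_i$. By (6.5) and (6.1), the off-diagonal terms contribute
$$\lessapprox\sigma\rho^3Q^2H^2=\rho^3Q^2Z^{-4}.$$
This proves (6.3), and with it Proposition B and Theorem 1. ∎
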